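\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\uu}{\mathsf u}
\newcommand{\vv}{\mathsf v}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Ornstein--Zernike asymptotics and isolated masses for the near-critical planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the truncated two-point function of the critical Ising model on $a\Z^2$ with a small field $a^{15/8}h$ up to a factor $1+o(1)$, uniformly over all distances much larger than $a$. Its decay rate is asymptotically $m_1h^{8/15}$ in every direction, where $m_1$ is the mass gap of the continuum field. We also prove that the mass spectral measure of this field is discrete below $2m_1$. In particular, $m_1$ is an isolated atom. The proof combines disagreement percolation with a transfer operator that is quasi-compact uniformly in $a$.
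\end{abstract}
\maketitle

\section{Introduction and main results}
Zamolodchikov \cite{Zam89} predicted that the critical planar Ising model in a magnetic field scales to a field theory with eight particles, three of which lie below the two-particle threshold. The limiting magnetization field was constructed in \cite{CGN15,CGN16}. Its mass gap was established in \cite{CJN20a}, and shorter proofs were found by Klausen and Raoufi \cite{KR22} and by Jiang and Klausen \cite{JK25}. A gap alone does not give a particle, since the bottom of the mass spectrum might carry no atom or might not be isolated. We exclude both possibilities, and we replace the exponential upper bound on the lattice by an asymptotic formula.

Let $\langle\cdot\rangle_{a,h}$ denote the infinite-volume Ising model on $a\Z^2$ at the critical inverse temperature $\beta_c$ with external field $H:=a^{15/8}h$. The bound of \cite{CJN20a,KR22,JK25} states that, for $0<H\le1$ and $x\ne0$,
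\begin{equation}\label{eq:old}
\langle\sigma_0;\sigma_x\rangle_{a,h}\le C_0a^{1/4}|x|^{-1/4}\exp[-C_1h^{8/15}|x|].
\end{equation}
By \cite[Section 4]{CJN21} and \cite{CJN20c}, for $z\neq0$ and lattice points $z_a\to z$,
\begin{equation}\label{eq:KL}
\lim_{a\downarrow0}a^{-1/4}\langle\sigma_0;\sigma_{z_a}\rangle_{a,1}=\cG(|z|),\qquad \cG(r)=\int K_0(mr)\,\rho(dm).
\end{equation}
(The convergence is locally uniform, by Messager--Miracle-Sol\'e monotonicity.) Here $K_0$ is the modified Bessel function, and the nonzero positive measure $\rho$ is the K\"all\'en--Lehmann measure of the continuum field. The mass gap $m_1:=\inf\operatorname{supp}\rho$ is positive by \eqref{eq:old}. On the lattice, the decay rate
\[\tau_{a,h}(x):=-\lim_{n\to\infty}\tfrac1n\log\langle\sigma_0;\sigma_{nx}\rangle_{a,h},\qquad x\in a\Z^2,\]
exists by Graham's inequality \cite{Gra82}; see \cite{Ott20}. Our results are as follows.

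\begin{theorem}\label{thm:lattice}
For every $\epsilon>0$ there are $H_0,K\in(0,\infty)$ such that, whenever $0<a^{15/8}h\le H_0$ and $x\in a\Z^2$,
\begin{align}
\Big|\frac{\tau_{a,h}(x)}{m_1h^{8/15}|x|}-1\Big|&\le\epsilon\qquad\text{if }x\ne0,\label{eq:mass}\\
\Big|\frac{\langle\sigma_0;\sigma_x\rangle_{a,h}}{a^{1/4}h^{2/15}\,\cG\big(\tau_{a,h}(x)/m_1\big)}-1\Big|&\le\epsilon\qquad\text{if }|x|\ge Ka.\label{eq:asym}
\end{align}
Moreover, for all sufficiently small $a^{15/8}h>0$ and all $x\neq0$, with absolute constants in both directions,
\begin{equation}\label{eq:twosided}
\langle\sigma_0;\sigma_x\rangle_{a,h}\asymp a^{1/4}|x|^{-1/4}\big(1+h^{8/15}|x|\big)^{-1/4}\exp[-\tau_{a,h}(x)].
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:spec}
The restriction of $\rho$ to $[0,2m_1)$ equals $\sum_iZ_i\delta_{m_i}$, where $Z_i>0$ and the sequence $m_1<m_2<\cdots$ is finite or converges to $2m_1$. In particular, $m_1$ is an isolated atom of $\rho$, and for every $M<2m_1$,
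\[\cG(r)=\sum_{i:\,m_i<M}Z_iK_0(m_ir)+O(e^{-Mr}),\qquad r\to\infty.\]
\end{theorem}

The rate $\tau_{a,h}(x)$ was known to be of order $h^{8/15}|x|$ \cite{CJN20a,CJN20b}. Ott \cite{Ott20} proved Ornstein--Zernike asymptotics for each fixed $H>0$, without uniformity as $H\downarrow0$. The analogue of \eqref{eq:twosided} at zero field and $\beta<\beta_c$ is due to D'Alimonte and Manolescu \cite{DM25}; see \cite{Pan26} for a recent overview. Camia, Jiang and Newman \cite{CJN21} asked whether $\rho$ has an atom at $m_1$ and a gap above it, and Theorem \ref{thm:spec} answers both questions. (An isolated lowest mass for the two-dimensional $O(3)$ model is the subject of the recent preprint \cite{OAI26}.) The full conjecture of \cite{CJN20c,CJN21} is that there are exactly three atoms below $2m_1$, with the $E_8$ mass ratios. We do not prove this: we show neither that $m_2$ exists nor that the number of atoms is finite.

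We now describe the proof. Take $h=1$. A quantitative FKG inequality shows that the two-point function controls all other correlations between unit boxes, which gives mixing at every rate below $m_1$. We then cut the plane along parallel lines at a large distance $L$ and let the transfer operator act on sums of local functions. A change of spins at one place on a line is felt on the next line with probability about $e^{-m_1L}$. Two distant changes are both felt with probability about $e^{-2m_1L}$. Hence the operator is within about $e^{-2m_1L}$ of an operator whose rank is bounded uniformly in $a$, and Theorem \ref{thm:spec} follows. For Theorem \ref{thm:lattice} we must also exclude lattice eigenvalues that are invisible in the limit \eqref{eq:KL}. This is done by a Perron--Frobenius argument on the cone of increasing functions.

Several ingredients are borrowed. Disagreement percolation goes back to \cite{BM94}; we use the two-replica representation of \cite{CMR98} and the swapping identity of \cite{AHP20}. Uniformity in the boundary conditions comes from the inequality of Ding, Song and Sun \cite{DSS23}. The passage from bulk to boundary mixing follows the idea of \cite{MOS94}. Deducing local limit asymptotics from quasi-compactness is a classical method \cite{HH01}, and one-particle branches of transfer matrices are well understood in perturbative regimes \cite{MM95}.

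\section{Proofs of the main results}
\subsection{Disagreement percolation and other tools}
Replacing $a$ and $x$ by $h^{8/15}a$ and $h^{8/15}x$, we may assume that $h=1$. Thus $H=a^{15/8}$, and $a$ is always taken small. We write $\mu$ for the infinite-volume measure, $G_a(x):=\langle\sigma_0;\sigma_x\rangle_{a,1}$ and $\tau_a:=\tau_{a,1}$. Let $B_r(z)$ be the set of sites within distance $r$ of $z$, and $B_r:=B_r(0)$. The event that all spins in $A$ equal $\pm1$ is denoted by $\pm_A$. A site is \emph{pinned} if its spin is prescribed. Constants $c,C>0$ never depend on $a$. Statements proved on finite graphs are also used for their infinite-volume limits.

Besides the FKG, GKS and GHS inequalities, \eqref{eq:old} and \eqref{eq:KL}, we use the following facts.
\begin{itemize}
\item \emph{RSW} \cite{DHN11}. In the critical FK-Ising model on a rectangle of given aspect ratio, open crossings and dual-open crossings have probability bounded below, uniformly in the size and the boundary conditions.
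\item At zero field, $\langle\sigma_0\sigma_x\rangle_{a,0}\sim c_*(a/|x|)^{1/4}$ as $|x|/a\to\infty$, and the magnetization at the centre of $B_1$ with plus boundary conditions is at most $Ca^{1/8}$ \cite{CHI15,DHN11}.
\item \cite[Theorem 1.1]{DSS23}. Consider a finite ferromagnetic Ising model, a vertex $o$ and a set $D\not\ni o$. The difference between the expectations of $\sigma_o$ given $+_D$ and given $-_D$ is maximal, over all external fields with values in $[-\infty,\infty]$ off $D$, when the field vanishes.
\end{itemize}
Let $\varphi_z$ be the conditional expectation of $\sigma_z$ under $\mu$ given the spins outside $B_1(z)$. It depends only on spins in $B_2(z)$. By GHS, the field raises the magnetization with plus boundary conditions by at most $H\sum_{y\in B_1}\langle\sigma_0\sigma_y\rangle_{a,0}\le Ca^{1/8}$. Together with FKG, GKS and GHS, this gives
\begin{equation}\label{eq:local}
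|\varphi_z|\le Ca^{1/8},\qquad 0\le\langle\sigma_0\sigma_x\rangle_{a,0}-G_a(x)\le Ca^{1/4}.
\end{equation}

\subsubsection*{Two replicas}
Let $\sigma,\sigma'$ be independent Ising configurations at $\beta_c$ with the same arbitrary fields and the same pinned sites, where the pinned values may differ. Each edge on which both $\sigma$ and $\sigma'$ are constant is declared \emph{open} with probability $1-e^{-4\beta_c}$, independently. Call the joint law $\PP$. A \emph{cluster} is a component of $\{\sigma\ne\sigma'\}$ for the open edges. On a cluster, $(\sigma,\sigma')$ is constant and equal to $(+,-)$ or $(-,+)$. A closed edge $xy$ has weight $e^{-2\beta_c}$ if $\sigma_x\sigma_y\sigma'_x\sigma'_y=1$, and weight $1$ otherwise. Therefore \emph{exchanging $\sigma$ and $\sigma'$ on a cluster preserves the weight}.

We write $A\lr D$ if $A$ and $D$ are joined by an open path on which $(\sigma,\sigma')=(+,-)$. This event is increasing in $(\sigma,-\sigma')$. So its conditional probability, given the spins on some set, is at most its probability when that set is pinned to $(+,-)$. We use this repeatedly. For disjoint sets $A,D$, let $\theta(A,D):=\PP(A\lr D)$ when $A\cup D$ is pinned to $(+,-)$ and all other pinned values agree in the two copies. Let $Z(\zeta,\xi)$ be the partition function with spins $\zeta$ on $A$ and $\xi$ on $D$.

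\begin{lemma}\label{lem:swap}
For arbitrary fields and pinned sites, the following hold.
\begin{enumerate}
\item[(a)] Suppose that the pinned values equal $(+,-)$ on $A$ and agree elsewhere. Let $\cD$ be the union of the clusters meeting $A$. The configuration equal to $\sigma'$ on $\cD$ and to $\sigma$ elsewhere has the law of $\sigma'$. It lies below $\sigma$ and differs from it exactly on $\cD$.
\item[(b)] $1-\theta(A,D)=\dfrac{Z(+,-)Z(-,+)}{Z(+,+)Z(-,-)}$.
\item[(c)] If $\dist(A,D)\ge r\ge1/10$ and $\operatorname{diam}A\le Kr$, then $\theta(A,D)\le1-c_K$. Moreover, the laws of the spins in $A$ given any two configurations on $D$ have densities at most $C_K$ with respect to each other. The same holds with $A$ and $D$ exchanged.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), exchange the copies on all clusters outside $\cD$. For (b), exchange them on the clusters meeting $D$. This is a weight-preserving bijection from the complement of $\{A\lr D\}$ onto all configurations with $(+,-)$ on $A$ and $(-,+)$ on $D$.

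For (c), write $1-\theta(A,D)=e^{-4t}$ and contract $A$ to a vertex $o$. By (b), we can choose the field at $o$ so that the expectation of $\sigma_o$ given $\pm_D$ is $\pm\tanh t$. By \cite{DSS23}, $\tanh t$ is at most the probability that $A$ is connected to $D$ in the critical FK model with $A$ wired and $D$ wired. Cover the points at distance $r/2$ from $A$ by a bounded number of balls of radius $r/20$. By RSW and FKG, with probability at least $c_K$ each ball is surrounded by a dual circuit within distance $r/10$ of its centre. This disconnects $A$ from $D$, so $t\le C_K$.

The FKG lattice condition passes to marginals. Hence $\log\frac{Z(\zeta,\xi)Z(-,-)}{Z(\zeta,-)Z(-,\xi)}$ is increasing in $\zeta$ and $\xi$, and it lies in $[0,4t]$. Every cross-ratio of $Z$ therefore lies in $[e^{-8t},e^{8t}]$, which gives the density bounds.
\end{proof}

\subsection{Mixing at every rate below $m_1$}
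For a measure $\nu$ and a set $Q$, put $\Delta_Qf:=\nu(f\mid+_Q)-\nu(f\mid-_Q)$. If $f$ is increasing, then $\Delta_Qf$ is nonnegative and increasing in $Q$. The following quantitative FKG inequality is used both here and in the Perron--Frobenius argument.

\begin{lemma}\label{lem:fkg}
Let $Q\subset\mathbb R^2$ be convex with diameter at most $K$, and let $U$ be the set of sites at distance less than $1$ from $Q$. Let $\nu$ be an Ising measure at $\beta_c$ with field $H$ and no pinned sites in $U$, and with arbitrary fields and pinned sites elsewhere. If $f,g$ are bounded increasing functions of the spins outside $U$, then
\[\Cov_\nu(f,g)\ge c_K\,\Delta_Qf\,\Delta_Qg.\]
\end{lemma}
\begin{proof}
Take two replicas of $\nu$. Then $2\Cov_\nu(f,g)$ is the expectation of $X:=(f(\sigma)-f(\sigma'))(g(\sigma)-g(\sigma'))$. Given $\sigma+\sigma'$ and the open edges, the clusters have independent symmetric signs. Both factors of $X$ are odd increasing functions of these signs, so the conditional expectation of $X$ is nonnegative by Harris' inequality.

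Let $\mathcal O$ be the event that some cluster contains an open circuit around $Q$ in $\{1/3\le\dist(\cdot,Q)\le2/3\}$. It does not depend on the signs, and $\PP(\mathcal O)\ge c_K$ by Lemma \ref{lem:circuit} in the appendix. On $\mathcal O$, condition on the innermost such circuit $\gamma$ and on everything on and inside it. Outside $\gamma$ the copies are independent, with opposite constant boundary values. The conditional expectation of $X$ is therefore
\[\Cov_\nu(f,g\mid+_\gamma)+\Cov_\nu(f,g\mid-_\gamma)+\Delta_\gamma f\,\Delta_\gamma g\ \ge\ \Delta_Qf\,\Delta_Qg.\]
Here we used FKG, and the fact that pinning $\gamma$ has the same effect on $f$ and $g$ as pinning $\gamma$ and its interior.
\end{proof}

Let $u(r):=\PP(B_2\lr B_r^c)$ for the model with field $H$ in $B_r$ and with $B_r^c$ pinned to $(+,-)$.

\begin{lemma}\label{lem:sharp}
For every $m<m_1$ there is $C$ such that $u(r)\le Ce^{-mr}$ for all $r\geq3$ and all small $a$.
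\end{lemma}
\begin{proof}
Let $|z|\ge20$, $A:=B_2$ and $D:=B_2(z)$. We first show that, for the measure $\mu$,
\begin{equation}\label{eq:block}
\theta(A,D)\le Ca^{-1/4}G_a(z).
\end{equation}
For signs $s,t$, put $R_{st}:=\mu(s_A\cap t_D)/(\mu(s_A)\mu(t_D))$. Consider the increasing function
\[g:=\mathbf 1_{+_D}/\mu(+_D)-\mathbf 1_{-_D}/\mu(-_D).\]
By FKG, $R_{++}$ and $R_{--}$ are at least $1$, while $R_{+-}$ and $R_{-+}$ are at most $1$. So Lemma \ref{lem:swap}(b) gives
\[\theta(A,D)\le(R_{++}-R_{-+})+(R_{--}-R_{+-})=\Delta_Ag.\]
Fix a site $x$ with $4\le|x|\le5$. By \eqref{eq:KL} and \eqref{eq:local},
\[ca^{1/4}\le G_a(x)=\Cov(\varphi_0,\sigma_x)\le Ca^{1/8}\Delta_A\sigma_x.\]
Hence $\Delta_D\sigma_{x+z}=\Delta_A\sigma_x\ge ca^{1/8}$. Applying Lemma \ref{lem:fkg} around $D$ and then around $A$, we get
\[G_a(z)=\Cov(\sigma_x,\sigma_{x+z})\ge ca^{1/8}\Delta_D\sigma_x=ca^{1/8}\Cov(\sigma_x,g)\ge ca^{1/4}\Delta_Ag.\]
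This proves \eqref{eq:block}.

Now fix $\epsilon>0$ with $(1-\epsilon)m_1>m$, and let $s$ be large. The event $B_2\lr B_s^c$ implies that $B_2\lr B_2(z)$ inside $B_{(1-\epsilon)s+3}$, for one of at most $Cs$ sites $z$ with $\big||z|-(1-\epsilon)s\big|\le1$. By Lemma \ref{lem:swap}(c), the law of each copy in that ball has density at most $C_\epsilon$ with respect to $\mu$. Thus \eqref{eq:block} and \eqref{eq:KL} yield
\[\limsup_{a\downarrow0}u(s)\le C_\epsilon s\,\cG((1-\epsilon)s-1)\le C_\epsilon s\,e^{-(1-\epsilon)m_1s}.\]

Finally, a path from $B_2$ to $B_{r+s+3}^c$ contains a path from $B_2$ to $B_s^c$ and, after its last visit to $B_s$, a path outside $B_s$. Given everything outside $B_s$, the first exists with probability at most $u(s)$. The second forces $B_2(z)\lr B_r(z)^c$ for one of at most $Cs$ sites $z\in B_{s+1}$. Hence
\[u(r+s+3)\le Cs\,u(s)\,u(r).\]
Choose $s$ so that $Cs\,u(s)\le e^{-m(s+3)}$ for all small $a$, and iterate.
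\end{proof}

Along a straight boundary we need only some positive rate. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:half}
Let $\mathbb H$ be any half-plane. Suppose that, within $B_r(z)\setminus B_3(z)$, the sites of $\mathbb H$ are pinned to the same arbitrary values in both copies, and the other sites are unpinned with field $H$. Then, whatever the conditions elsewhere, $\PP(B_3(z)\lr B_r(z)^c)\le Ce^{-cr}$ with absolute constants.
\end{lemma}

\subsection{The transfer operator and the proof of Theorem \ref{thm:spec}}
Fix a unit vector $e$ and a large $L$. Let $\uu,\vv\in a\Z^2$ be sites closest to $Le$ and $e^\perp$. For $n,k\in\Z$, the \emph{block} $Q_{n,k}$ consists of the sites $t\uu+s\vv$ with $n-1/L<t\le n$ and $k\le s<k+1$. It is approximately a unit square. \emph{Row} $n$ is $\bigcup_kQ_{n,k}$.

For a configuration $\eta$ on row $0$, let $\mu^\eta$ be the Gibbs measure on $\{t>0\}$ with field $H$ and boundary condition $\eta$. By Lemmas \ref{lem:swap}(a) and \ref{lem:half}, it is unique and continuous in $\eta$. Under $\mu$ the rows form a Markov chain. Its transition operator is $Pf(\eta)=\mu^\eta(f)$, where $f$ is evaluated on row $1$.

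An \emph{elementary pair at $k$} is a pair $\eta\le\eta'$ of row configurations that differ only in block $k$. Lemma \ref{lem:swap}(a) couples $\mu^{\eta'}$ and $\mu^\eta$ monotonically, with a finite disagreement set $\cD$.

\begin{lemma}\label{lem:infl}
Let $m<m_1$ and $n\geq1$. For small $a$ the following hold, with constants independent of $L$ and $n$.
\begin{enumerate}
\item[(a)] Changing $\eta$ in one block changes the law of the spins at distance at least $r$ from that block by at most $Ce^{-cr}$ in total variation.
\item[(b)] For an elementary pair, the expected number of blocks of row $n$ met by $\cD$ is at most $CnLe^{-mnL}$.
\item[(c)] Let $\eta^i,\eta^j,\eta^{ij}$ be obtained from $\eta$ by setting block $i$, block $j$, or both to plus. If $|i-j|\geq R_0(L)$, then the restriction of $\mu^{\eta^{ij}}-\mu^{\eta^i}-\mu^{\eta^j}+\mu^\eta$ to row $1$ has total variation at most $CL^2e^{-2mL}$.
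\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from Lemma \ref{lem:half}, by comparing both configurations with the one in which the block is plus. For a pair at $k$, the set $\cD$ meets $Q_{n,k'}$ with probability at most $\min\{u(nL-3),Ce^{-c|k-k'|}\}$. Summing over $k'$ gives (b).

For (c), let $U_i,U_j$ be balls of radius $r:=|i-j|/3$ around the two blocks. By (a), the four marginals outside $U_i\cup U_j$ agree up to $Ce^{-cr}$, so we may replace them by a common one. Given the spins outside, the two balls are independent. The alternating sum is then the product of a difference of two measures in $U_i$ and a difference of two measures in $U_j$. Apply the bound in the proof of (b) to blocks within distance $r/2$ of the centre, and Lemma \ref{lem:half} to the rest. This shows that each difference has total variation at most $CLe^{-mL}+Ce^{-cr}$ on row $1$. Take $R_0$ so large that $e^{-cr}\le e^{-2mL}$.
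\end{proof}

\subsubsection*{Potentials}
Fix $0<\kappa\le c/10$, with $c$ as in Lemma \ref{lem:infl}(a). A \emph{potential} is a family $F=(F_I)$ indexed by the finite intervals $I\subset\Z$. Here $F_I$ is a complex function of the blocks in $I$, and it vanishes whenever an end block of $I$ is all plus. Let $\cB$ be the Banach space of potentials with
\[\|F\|:=\sup_Ie^{\kappa|I|}\|F_I\|_\infty<\infty.\]
We regard $F$ as the formal sum $\sum_IF_I$. Its increments under changes in finitely many blocks converge absolutely, and they determine $F$. Indeed, let $\psi(i,j)$ be the value of the sum when all blocks outside $[i,j]$ are set to plus, with the all-plus value if $i>j$. Then
\begin{equation}\label{eq:comp}
F_{[i,j]}=\psi(i,j)-\psi(i+1,j)-\psi(i,j-1)+\psi(i+1,j-1).
\end{equation}
The same formula assigns a potential to any function of a row configuration. We define the transfer operator by
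\[(TF)_J:=\sum_I(PF_I)_J.\]
For an elementary pair put $\nabla F:=F(\eta')-F(\eta)$. Let $|F|_k$ be the supremum of $|\nabla F|$ over the pairs at $k$, and let $|F|_*:=\sup_k|F|_k\le C\|F\|$. Telescoping over the blocks met by $\cD$ and using Lemma \ref{lem:infl}(b), we obtain
\begin{equation}\label{eq:weak}
|T^nF|_*\le CnLe^{-mnL}|F|_*.
\end{equation}

Say that $F$ has \emph{momentum} $p\in\mathbb C$ if $F_{I+1}$ is $e^{ip}$ times the translate of $F_I$, for all $I$. Such an $F$ is determined by $(F_{[0,n]})_{n\ge0}$. These sequences, with the same weighted norm, form a Banach space $\mathcal X$ that does not depend on $p$. The operator $T$ induces an operator $T_p$ on $\mathcal X$. For real $p$ we identify $\mathcal X$ with the corresponding subspace of $\cB$.

\begin{proposition}\label{prop:qc}
Let $m_1<M<2m_1$. There are $\kappa,L,N,C$ such that, with $\vartheta:=e^{-ML}$, the following hold for all small $a$.
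\begin{enumerate}
\item[(a)] $\|T\|\le C$, and $\|TF\|\le\vartheta\|F\|+C|TF|_*$ for all $F\in\cB$.
\item[(b)] $T_p$ is analytic in $p$, with $\|T_p\|\le C$, for $|\im p|\le\kappa/2$.
\item[(c)] For real $p$, $T_p$ is within distance $\vartheta$ of an operator of rank at most $N$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $J=[i,j]$, and put $q(I):=\max\{\dist(i,I),\dist(j,I)\}$. By \eqref{eq:comp} and Lemma \ref{lem:infl},
\[\|(PF_I)_J\|_\infty\le C\|F_I\|_\infty\min\{e^{-cq(I)},\epsilon_J\},\]
where $\epsilon_J:=L^2e^{-2mL}$ if $|J|>R_0$, and $\epsilon_J:=1$ otherwise. An interval with $q(I)=q$ has the form $[i+q-\alpha,\,j-q+\alpha']$ with $\alpha,\alpha'\ge0$. Its length is $|J|-2q+\alpha+\alpha'$. Therefore
\begin{equation}\label{eq:LY}
e^{\kappa|J|}\|(TF)_J\|_\infty\le C_\kappa\|F\|\sum_{q\ge0}e^{2\kappa q}\min\{e^{-cq},\epsilon_J\}\le C_\kappa\,\epsilon_J^{1-3\kappa/c}\|F\|.
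\end{equation}
Complex momentum adds a factor of at most $e^{|\im p|(q+\alpha)}$ to each term, so we also obtain (b). Choose $m<m_1$ and $\kappa$ with $2m(1-3\kappa/c)>M$. Then choose $L$ so that the right side of \eqref{eq:LY} is at most $\frac12\vartheta\|F\|$ when $|J|>R_0$. Since $\|(TF)_J\|_\infty\le2|TF|_*$ for every $J$, part (a) follows.

For (c), it remains to approximate the components $(TF)_{[0,n]}$ with $n<R_0$. They involve only configurations $\eta$ that are plus outside $A_0:=\bigcup_{0\le k<R_0}Q_{0,k}$. We claim that, for each $\epsilon>0$, these configurations fall into $N(\epsilon)$ classes, with $N(\epsilon)$ independent of $a$, such that within a class the laws of row $1$ under $\mu^\eta$ differ by at most $\epsilon$.

Let $A_1$ and $A_2$ be the sets of sites of $\{t>0\}$ whose distance from $A_0$ lies in $[1,2]$ and in $[3,4]$, respectively. Let $\nu_1,\nu_2$ be their laws when $\eta$ is all plus. By Lemma \ref{lem:swap}(c), the law of $A_1$ under $\mu^\eta$ has a density $f_\eta\le C$ with respect to $\nu_1$. The conditional law of $A_2$ given $A_1$ does not depend on $\eta$, and it has density at most $C$ with respect to $\nu_2$. So the density of the law of $A_2$ is $\mathsf Kf_\eta$, where $\mathsf K:L^2(\nu_1)\to L^2(\nu_2)$ has Hilbert--Schmidt norm at most $C$. The $n$th singular value of $\mathsf K$ is thus at most $C/\sqrt n$. Hence the functions $\mathsf Kf_\eta$ are covered by $N(\epsilon)$ sets of diameter $\epsilon$ in $L^2(\nu_2)$. The claim follows from the Markov property.

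Now replace $\eta$ by a representative of its class in the function $\eta\mapsto TF(\eta)-TF(+)$, and take the components \eqref{eq:comp} of the result. This defines an operator of rank at most $N(\epsilon)$. The error in norm is at most
\[Ce^{\kappa R_0}\|F\|\sum_Ie^{-\kappa|I|}\min\{\epsilon,R_0e^{-c\dist(I,[0,R_0])}\},\]
which is less than $\frac12\vartheta\|F\|$ for small $\epsilon$.
\end{proof}

From now on $M,\kappa,L$ are fixed, and constants may depend on them. We will use the following consequence of \eqref{eq:comp}. If the increments of functions $\Psi_k$ in block $i$ are at most $Ce^{-c|i-k|}$, then
\begin{equation}\label{eq:sum}
\Big\|\sum_ke^{ipk}(\Psi_k)_{[0,n]}\Big\|_\infty\le Ce^{-cn/4}\le Ce^{-\kappa n},\qquad|\im p|\le\kappa/2.
\end{equation}

\subsubsection*{The two-point function}
Let $b$ be a site in the cell $\{t\uu+s\vv:0\le s,t<1\}$, and put
\[g_n(p):=a^{-1/4}\sum_{k\in\Z}e^{ipk}G_a(b+n\uu+k\vv).\]
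Let $\Psi_k(\eta):=\mu^\eta(\sigma_{b+\uu+k\vv})$, and define
\[F^p:=a^{-1/8}\sum_ke^{ipk}\Psi_k,\qquad \ell_p(F):=a^{-1/8}\sum_I\Cov_\mu(\sigma_{-\uu},F_I),\]
where $F$ has momentum $p$ and is evaluated on row $0$. In both definitions the spin $\sigma_z$ may be replaced by $\varphi_z$. So \eqref{eq:local}, \eqref{eq:sum} and Lemmas \ref{lem:sharp} and \ref{lem:infl}(a) show that $F^p\in\mathcal X$ and $\ell_p\in\mathcal X^*$ are analytic and bounded, uniformly in $a$ and $b$, for $|\im p|\le\kappa/2$. The Markov property gives
\begin{equation}\label{eq:rep}
g_n(p)=\ell_p(T_p^{n-2}F^p),\qquad n\ge2.
\end{equation}

Let $a\downarrow0$ and $b\to t_0e+s_0e^\perp$. The Fourier transform of $s\mapsto K_0(m\sqrt{t^2+s^2})$ at $q$ is $\pi e^{-tE}/E$, where $E=E(m,q):=\sqrt{m^2+q^2}$. Hence \eqref{eq:old}, \eqref{eq:KL} and Poisson summation give, for real $p$,
\begin{equation}\label{eq:limit}
\lim g_n(p)=\sum_{q\in p+2\pi\Z}e^{-iqs_0}\int\frac{\pi}{E(m,q)}\,e^{-(t_0+nL)E(m,q)}\,\rho(dm).
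\end{equation}

\subsubsection*{A limit operator}
To keep track of uniformity in $a$, fix a sequence $a_j\downarrow0$ and a free ultrafilter $\cU$. Let $\hat\cB$ and $\hat{\mathcal X}$ be the Banach ultraproducts \cite{Hei80}. Their elements are bounded sequences $(F_j)$, normed by $\lim_\cU\|F_j\|$, modulo sequences of norm zero. Bounded sequences of operators, functionals and seminorms pass to the ultraproduct; we mark the operators and functionals with hats. Rank bounds are preserved. Moreover, $z-\hat T_p$ is invertible if and only if the operators $z-T_p$ have uniformly bounded inverses for a set of $j$ in $\cU$.

By Proposition \ref{prop:qc}(c), for real $p$ the resolvent of $\hat T_p$ is meromorphic in $\{|z|>\vartheta\}$. Its poles are eigenvalues of finite multiplicity.

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Take $b=0$ and $p=0$. The right side of \eqref{eq:limit} equals $\int y^{n-2}\varsigma(dy)$ for a finite positive measure $\varsigma$ on $[0,e^{-m_1L}]$. By \eqref{eq:rep}, for large $|z|$,
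\begin{equation}\label{eq:stieltjes}
\int\frac{\varsigma(dy)}{z-y}=\hat\ell_0\big((z-\hat T_0)^{-1}F^0\big).
\end{equation}
The right side is meromorphic in $\{|z|>\vartheta\}$. By Stieltjes inversion, the support of $\varsigma$ has no accumulation point in $(\vartheta,\infty)$. The term $q=0$ in \eqref{eq:limit} shows that this support contains $e^{-mL}$ for every $m\in\operatorname{supp}\rho$. So $\operatorname{supp}\rho$ has no accumulation point in $[0,M)$, and $M<2m_1$ was arbitrary. The expansion of $\cG$ follows from the bound $K_0(mr)\le e^{-M(r-1)}K_0(m)$, valid for $m\ge M$ and $r\ge1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lattice}}
Put $\lambda:=e^{-m_1L}>\vartheta$. We prove the following proposition after the theorem.

\begin{proposition}\label{prop:PF}
The number $\lambda$ is an algebraically simple eigenvalue of $\hat T_0$, and the rest of the spectrum of $\hat T_0$ lies in $\{|z|<\lambda\}$. For real $p\notin2\pi\Z$, the spectral radius of $\hat T_p$ is less than $\lambda$.
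\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $a_j\downarrow0$ and $x_j\in a_j\Z^2$ with $|x_j|\to\infty$ and $x_j/|x_j|\to e$. We claim that, along $\cU$,
\begin{equation}\label{eq:claim}
\frac{\tau_{a_j}(x_j)}{|x_j|}\to m_1,\qquad a_j^{-1/4}G_{a_j}(x_j)\sim Z_1\sqrt{\frac{\pi}{2m_1|x_j|}}\;e^{-\tau_{a_j}(x_j)}.
\end{equation}
Use the rows associated with $e$, and write $x_j=b_j+n_j\uu+k_j\vv$ with $b_j$ in the cell. Then $n_j\to\infty$ and $k_j/n_j\to0$. Let $t_0e+s_0e^\perp:=\lim_\cU b_j$.

We apply Proposition \ref{prop:PF}, analytic perturbation theory and compactness in $p$. For every small $p_0>0$ we obtain $\xi_0>0$, $\varrho<1$ and a set of $j$ in $\cU$ for which
\begin{equation}\label{eq:decomp}
g_n(p)=\mathbf 1_{|\re p|\le p_0}\,A_j(p)\lambda_j(p)^n+O\big((\varrho\lambda)^n\big),\qquad|\re p|\le\pi,\ |\im p|\le\xi_0,
\end{equation}
uniformly in $j$ and $n\ge2$. Indeed, the resolvent bounds for $\hat T_p$ transfer to $T_p$ on compact sets of $(z,p)$. A Riesz projection of rank one for $\hat T_p$ comes from projections of rank one for $T_p$. Here $\lambda_j(p)$ is the simple eigenvalue of $T_p$ near $\lambda$, and it does not depend on $b$. The functions $\lambda_j$ and $A_j$ are analytic and uniformly bounded on a fixed disc around $0$, so they converge along $\cU$ with all derivatives.

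Since $m_1$ is an isolated atom, comparing \eqref{eq:decomp} with \eqref{eq:limit} for small real $p$ and $n\to\infty$ identifies the limits:
\[\lambda_j(p)\to e^{-LE(m_1,p)},\qquad A_j(p)\to\frac{\pi Z_1}{E(m_1,p)}\,e^{-t_0E(m_1,p)-ips_0}.\]
For small real $\xi$, the operator $T_{-i\xi}$ is real, so $\Lambda_j(\xi):=\log\lambda_j(-i\xi)$ is real. It converges to the strictly convex function $-L\sqrt{m_1^2-\xi^2}$. For small $s$, let $\xi$ solve $\Lambda_j'(\xi)=s$, and put $\Lambda_j^*(s):=s\xi-\Lambda_j(\xi)$. If $p_0$ and $\xi$ are small, then
\[|\lambda_j(q-i\xi)|\le e^{\Lambda_j(\xi)-cq^2}\qquad\text{for real }|q|\le p_0.\]
Invert the Fourier series $g_n$ along the line $\im p=-\xi$, with $s=k/n$. Laplace's method gives
\begin{equation}\label{eq:laplace}
a_j^{-1/4}G_{a_j}(b_j+n\uu+k\vv)=(1+o(1))\,\frac{A_j(-i\xi)}{\sqrt{2\pi n\Lambda_j''(\xi)}}\;e^{-n\Lambda_j^*(k/n)}
\end{equation}
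as $n\to\infty$, uniformly in $j$ and in $|k|\le\epsilon_0n$, for some $\epsilon_0>0$.

The same formula holds for $b_j=0$. Every site has a multiple in $\Z\uu+\Z\vv$, and $\tau_a$ is homogeneous. Hence
\[\tau_{a_j}(t\uu+s\vv)=t\Lambda_j^*(s/t)\qquad\text{for all sites with }|s|\le\epsilon_0t.\]
This gives the first part of \eqref{eq:claim}. The gradient of the right side in $(t,s)$ is $(-\Lambda_j(\xi),\xi)$, which tends to $(m_1L,0)$ as $j\to\cU$ and $s/t\to0$. Therefore
\[\tau_{a_j}(x_j)=n_j\Lambda_j^*(k_j/n_j)+m_1t_0+o(1).\]
Insert this into \eqref{eq:laplace}, together with $A_j(-i\xi)\to\pi Z_1e^{-m_1t_0}/m_1$, $\Lambda_j''(\xi)\to L/m_1$ and $n_jL\sim|x_j|$. We obtain the second part of \eqref{eq:claim}.

Suppose that \eqref{eq:mass} fails along a sequence with $a_j\downarrow0$. By homogeneity we may assume that $|x_j|\to\infty$, and a subsequence then contradicts \eqref{eq:claim}. Suppose next that \eqref{eq:asym} fails along a sequence with $a_j\downarrow0$ and $|x_j|/a_j\to\infty$. We may assume that $|x_j|\to r\in[0,\infty]$.
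\begin{itemize}
\item If $r=\infty$, this contradicts \eqref{eq:claim}, because $\cG(t/m_1)\sim Z_1\sqrt{\pi/(2t)}\,e^{-t}$ as $t\to\infty$ by Theorem \ref{thm:spec}.
\item If $0<r<\infty$, it contradicts \eqref{eq:KL} and \eqref{eq:mass}.
\item If $r=0$, then \eqref{eq:local} gives $G_{a_j}(x_j)\sim c_*(a_j/|x_j|)^{1/4}$, and also $\cG(t)\sim c_*t^{-1/4}$ as $t\downarrow0$. With \eqref{eq:mass}, this is again a contradiction.
\end{itemize}
Finally, $\cG(t)\asymp t^{-1/4}(1+t)^{-1/4}e^{-m_1t}$, so \eqref{eq:twosided} holds for $|x|\ge Ka$. For $|x|<Ka$ it follows from \eqref{eq:local}.
\end{proof}

\begin{remark}
The asymptotics persist in finite volume. Suppose that $h=1$, $|x-y|\ge5$, and both points are at distance at least $r\ge2|x-y|$ from the boundary. By \eqref{eq:local} and Lemmas \ref{lem:swap}(a) and \ref{lem:sharp}, the covariance under any boundary condition differs from $G_a(x-y)$ by at most $Ca^{1/4}e^{-3m_1r/4}$. This is negligible as $r\to\infty$.
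\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:PF}]
For a real potential $F$, let $d(F)$ be the supremum of $\max\{-\nabla F,0\}$ over all elementary pairs. The functional $d$ is sublinear, and on the lattice it vanishes exactly when $F$ is increasing.

\smallskip\noindent\emph{Step 1: two inequalities on the lattice.}
Fix an elementary pair $\eta\le\eta'$ at $k_0$. Let $A$ be the set where $\eta\neq\eta'$, and put $\theta_k:=\theta(A,Q_{1,k})$. Lemmas \ref{lem:swap}(c) and \ref{lem:half} give $\theta_k\le\min\{1-c,\,Ce^{-c|k-k_0|}\}$. Define
\[V(\eta):=\sum_k\log\frac{\mu^\eta(+_{Q_{1,k}})}{\mu^\eta(-_{Q_{1,k}})}.\]
By Lemma \ref{lem:swap}(b), $\nabla V=-\sum_k\log(1-\theta_k)$. By \eqref{eq:sum}, $V$ is a potential with $\|V\|\le C$. For every $N\geq1$,
\begin{equation}\label{eq:V}
\nabla V\le CN\max_{|k-k_0|\le N}\theta_k+Ce^{-cN}.
\end{equation}
The set $\cD$ meets $Q_{1,k}$ with probability at most $\theta_k$. Telescoping over the blocks gives our first inequality:
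\begin{equation}\label{eq:upper}
-d(F)\,\nabla V\le\nabla TF\le|F|_*\nabla V.
\end{equation}
In particular, $d(TF)\le Cd(F)$, and $TF+d(F)V$ is increasing.

The second inequality states that, if $F$ is increasing and $|k-k'|\le N$, then
\begin{equation}\label{eq:lower}
\nabla T^2F\ge c_N\,\theta_{k'}\big(|TF|_k-Ce^{-\kappa N/2}\|F\|\big).
\end{equation}
To prove it, we may truncate $F$ to $\sum_{I\subset[-n,n]}F_I$, which is bounded and increasing, and let $n\to\infty$ at the end. We have $\nabla T^2F=\Cov_{\mu^\eta}(F,R)$. Here $F$ is evaluated on row $2$, and $R:=d\mu^{\eta'}/d\mu^\eta$ is an increasing function of the spins adjacent to row $0$. Apply Lemma \ref{lem:fkg} with $Q:=\bigcup_{|i-k|\le N}Q_{1,i}$.

The numbers $R_\pm:=\mu^\eta(R\mid\pm_{Q_{1,k'}})$ satisfy $R_+\ge1$ and $R_-/R_+=1-\theta_{k'}$. Hence $\Delta_QR\ge R_+-R_-\ge\theta_{k'}$. Since $TF$ is increasing, FKG gives
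\[\Delta_QF\ge\inf_\xi\,[TF(+_Q,\xi)-TF(-_Q,\xi)],\]
where $\xi$ ranges over configurations of the rest of row $1$. The bracket dominates the increment of $TF$ for every elementary pair at $k$ that equals $\xi$ outside $Q$. Changing $\xi$ affects that increment only through intervals $I\ni k$ with $|I|>N$, and so by at most $Ce^{-\kappa N/2}\|F\|$. This proves \eqref{eq:lower}.

Use \eqref{eq:lower} with $k=k'$ and a fixed large $N$, and combine it with \eqref{eq:V}. We obtain the following statement.
\begin{itemize}
\item[($*$)] For all $\alpha,\epsilon>0$ there is $K$ such that every increasing $F$ with $\|F\|\le1/\alpha$ and $\inf_k|TF|_k\ge\alpha$ satisfies $d(KT^2F-V)\le\epsilon$.
\end{itemize}

\smallskip\noindent\emph{Step 2: an increasing eigenvector.}
We now work in the ultraproduct, with $S:=\hat T/\lambda$. By Proposition \ref{prop:qc}(a), an eigenvector $F$ with real momentum and eigenvalue $|z|>\vartheta$ has $|F|_*>0$. Since \eqref{eq:weak} holds for every $n$ and every $m<m_1$, it follows that $|z|\le\lambda$. So the spectral radius of $\hat T_p$ is at most $\lambda$ for real $p$.

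Since $m_1$ is an atom of $\rho$, \eqref{eq:stieltjes} shows that $(z-\hat T_0)^{-1}F^0$ has a pole at $\lambda$. The potential $F^0$ is increasing, so $d$ vanishes on $\sum_nz^{-n-1}\hat T_0^nF^0$ for $z>\lambda$. The leading Laurent coefficient $\Phi$ at $\lambda$ is therefore real, has momentum zero, and satisfies
\[S\Phi=\Phi,\qquad d(\Phi)=0,\qquad|\Phi|_0=|\Phi|_*>0.\]
By \eqref{eq:upper}, any element $SF$ with $d(F)=0$ is represented by a sequence of increasing potentials. This applies to $\Phi$, so ($*$) gives $K$ with $d(K\Phi-V)\le\lambda/2$. Using \eqref{eq:upper} again, we get
\[d\big(SF+\lambda^{-1}Kd(F)\Phi\big)\le\tfrac12d(F)\]
for every real $F\in\hat\cB$. By iteration, with $K_1:=2K/\lambda$,
\begin{equation}\label{eq:iter}
d\big(S^nF+K_1d(F)\Phi\big)\le2^{-n}d(F),\qquad n\ge0.
\end{equation}
Applied to $\pm F$, this shows that $|S^nF|_*\le C|F|_*$ for all $n$. Hence there is no $F$ with $SF=F+\Phi$.

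\smallskip\noindent\emph{Step 3: the peripheral spectrum.}
Let $F\ne0$ have real momentum $p$ and satisfy $SF=e^{i\phi}F$ with $\phi$ real. For $|w|=1$ we have $\re(wF)=S^n\re(we^{-in\phi}F)$. So \eqref{eq:iter} shows that, for large $t$,
\[d\big(t\Phi-\re(wF)\big)=0\qquad\text{for all }|w|=1.\]
Let $t_*$ be the smallest $t\ge0$ with this property. Since $|F|_*>0$, we have $t_*>0$. Put $W_w:=t_*\Phi-\re(wF)$. The operator $S$ maps $W_w$ to $W_{we^{i\phi}}$, and translation by one block multiplies $w$ by $e^{\pm ip}$. Each $W_w$ is represented by increasing potentials. The lattice quantities $|W_w|_0$ are uniformly Lipschitz in $w$, so suprema and infima over $w$, and hence over $k$, commute with $\lim_\cU$.

Suppose first that $\min_w|W_w|_0>0$. Then ($*$) applies uniformly to all $W_w$. By \eqref{eq:upper}, $d(\lambda^{-1}|\Phi|_*V-\Phi)=0$. Hence there is $K_2>0$ such that
\[d(K_2W_w-\Phi)\le1/(2K_1)\qquad\text{for all }w.\]
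Apply \eqref{eq:iter} to $K_2W_{we^{-in\phi}}-\Phi$ and let $n\to\infty$. We get $d(K_2W_w-\Phi/2)=0$ for all $w$, which contradicts the minimality of $t_*$.

So $|W_w|_0=0$ for some $w$. By \eqref{eq:upper} for $\Phi$, the supremum of $\nabla V$ over the pairs at $0$ is at least $\lambda$ in the limit. By \eqref{eq:V}, there are then pairs at $0$ with $\theta_{k'}\ge c$ for some bounded $k'$. Apply \eqref{eq:lower} to $W_{we^{-2i\phi}}$ and these pairs, with $k$ fixed, and let $N\to\infty$. We find that $|W_{w'}|_k=0$ for every $k$, where $w':=we^{-i\phi}$. Thus $|W_{w'}|_*=0$. Translating and applying $S$, we get
\[\big|t_*\Phi-\re(w'e^{i(pk+\phi n)}F)\big|_*=0\qquad\text{for all }k\in\Z,\ n\ge0.\]
Unless $p,\phi\in2\pi\Z$, averaging over $k$ and $n$ gives $|\Phi|_*=0$, which is false. So $p,\phi\in2\pi\Z$.

In that case we may take $F$ real. Then $W_{w'}$ is fixed by $S$ and has $|W_{w'}|_*=0$, so it vanishes by Proposition \ref{prop:qc}(a). Hence $F$ is a multiple of $\Phi$. Step 2 excludes a Jordan block, and the spectrum in $\{|z|>\vartheta\}$ consists of isolated eigenvalues. The proposition follows.
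\end{proof}

\section*{Appendix}
We prove the two percolation estimates that were postponed. The first step of the next proof is a planar dual form of the switching lemma. Related crossing estimates for double random currents appear in \cite{DLQ21}.

\begin{lemma}\label{lem:circuit}
In the setting of Lemma \ref{lem:fkg}, $\PP(\mathcal O)\ge c_K$.
\end{lemma}
\begin{proof}
Let $\mathbb A$ be the graph induced by the sites with $1/3\le\dist(\cdot,Q)\le2/3$. Let $\mathcal O'$ be the event that $\mathbb A$ contains an open circuit around $Q$, with no condition on its spins.

First take the zero-field model on $\mathbb A$ with free boundary conditions and partition function $Z$. Reverse the sign of the couplings on the edges crossing a dual ray from $Q$ to infinity, and call the new partition function $\tilde Z$. In the FK expansion of $\tilde Z$, configurations with a circuit around $Q$ have weight zero, and the others keep their weight. So $\tilde Z/Z\le1-c_K$ by RSW and FKG.

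Now make the same change in both replicas, where an open edge is required to satisfy its coupling in both. The weights of closed edges do not change. If the open edges contain no circuit around $Q$, there is $g:\mathbb A\to\{\pm1\}$ such that $g_xg_y$ is the sign of the coupling on each open edge $xy$. The map $(\sigma,\sigma')\mapsto(g\sigma,g\sigma')$ then matches the weights in the two models. Therefore $Z^2(1-\PP(\mathcal O'))\le\tilde Z^2$, and $\PP(\mathcal O')\ge c_K$.

Next add the sites and edges of $U$ on the outer side of $\mathbb A$. This multiplies the weight by $Y(\sigma)Y(\sigma')$, where $Y$ is a positive combination of even spin products. Given the innermost open circuit $\gamma$, the expectation of this factor is $\langle Y\mid+_\gamma\rangle^2$, which is at least $\langle Y\rangle^2$ by GKS. So $\PP(\mathcal O')$ does not decrease. The inner side is added in the same way, using the outermost circuit. By spin-flip symmetry of $\sigma'$, the zero-field free model on $U$ satisfies $\PP_0(\mathcal O)\ge\frac12\PP_0(\mathcal O')\ge c_K$.

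Let $\PP_H$ be the same model with field $H$, and let $X:=H\sum_{x\in U}\sigma_x$. By GHS, $\langle e^X\rangle_0\le e^{\langle X^2\rangle_0/2}\le C_K$. By symmetry, $\langle e^{-2X}\rangle_H=1$. The Cauchy--Schwarz inequality now gives
\[\PP_0(\mathcal O)\le\langle e^X\rangle_0^2\;\PP_H(\mathcal O)^{1/2},\]
so $\PP_H(\mathcal O)\ge c_K$. Finally, apply Lemma \ref{lem:swap}(c) to $\{\dist(\cdot,Q)\le2/3\}$ and $\{\dist(\cdot,Q)\ge5/6\}$. It shows that the laws of the spins in $\mathbb A$ under $\nu$ and under the free model on $U$ with field $H$ are comparable.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:half}]
Let $w$ be large. Call a site $y$ with $B_{3w^2}(y)\subset B_r(z)\setminus B_3(z)$ \emph{bad} if $B_{w^2}(y)\lr B_{2w^2}(y)^c$. Condition on everything outside $B_{2w^2}(y)$. If $y$ is bad, consider a subpath crossing from distance $1.2w^2$ to distance $1.8w^2$ from $y$ and staying between these distances.

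If the subpath has a point at distance more than $w+2$ from $\mathbb H$, then $B_2(y')\lr B_w(y')^c$ for one of at most $Cw^4$ balls $B_w(y')$ without pinned sites. This has probability at most $Cw^4u(w)$.

Otherwise, the subpath stays within distance $w+2$ of $\partial\mathbb H$. Place disjoint annuli with radii $2w$ and $4w$ along $\partial\mathbb H$, with centres $10w$ apart. The subpath crosses at least $cw$ consecutive annuli. By Lemma \ref{lem:swap}(c), each is crossed with conditional probability at most $1-c$. So this case has probability at most $Cw(1-c)^{cw}$.

By Lemma \ref{lem:sharp}, the conditional probability that $y$ is bad is therefore as small as we wish, once $w$ is a large constant. Fix a grid of mesh about $w^2/2$. A path from $B_3(z)$ to $B_r(z)^c$ produces a self-avoiding $*$-path of at least $cr/w^2-C$ bad grid points, starting within distance $Cw^2$ of $z$. A fixed fraction of these points are at mutual distance more than $5w^2$. A Peierls count completes the proof.
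\end{proof}

\end{document}
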